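\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\wsh}{\mathfrak{w}sh}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\ms}{\operatorname{SS}}
\newcommand{\msi}{\operatorname{SS}^{\infty}}
\newcommand{\mhom}{\mu hom}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
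\newcommand{\tM}{\widetilde{M}}
\newcommand{\tN}{\widetilde{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}

\title{\textbf{Sheaf quantization of contactomorphisms\\ of cosphere bundles}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ and $N$ be closed manifolds of dimension $n\geq 4$ whose fundamental groups are not infinite virtually cyclic. We show that every coorientation-preserving contactomorphism $S^*M\to S^*N$ is induced by an equivalence $\Sh(M)\simeq\Sh(N)$, over any field of characteristic zero. We assume neither an isotopy nor an extension over the zero sections.

It follows that the categories of wrapped sheaves, and the partially wrapped Fukaya categories of these cotangent bundles, depend only on the contact boundary and the stop. The quantization theorem fails for $S^1\times S^{n-1}$.
\end{abstract}

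\tableofcontents

\section{Introduction}

A sheaf $F$ on a manifold $M$ has a microsupport at infinity $\msi(F)$, a closed subset of the cosphere bundle $S^*M$. Kashiwara and Schapira showed that their theory is locally a contact invariant: every germ of a contactomorphism is induced by a germ of a sheaf kernel \cite[Chapter 7]{KS}. The basic global result is due to Guillermou, Kashiwara and Schapira \cite{GKS}: every contact \emph{isotopy} of $S^*M$ is induced by an invertible kernel on $M\times M$. It has been extended in the direction of $C^0$ contact geometry in \cite{AIKL}.

Kuo \cite{Kuo} used this action of isotopies to define the category $\wsh_\Lambda(M)$ of wrapped sheaves with stop $\Lambda\subseteq S^*M$. For a subanalytic isotropic stop he identified it with the category $\Sh_\Lambda(M)^c$ of compact objects. By Ganatra, Pardon and Shende \cite{GPS}, the latter is $\Perf\mathcal{W}(T^*M,\Lambda)^{op}$. All of the wrapping takes place in $S^*M$, yet each of these categories is defined using more: the base $M$, or the filling $T^*M$. We ask whether the extra information matters. This amounts to asking whether the theorem of \cite{GKS} holds for an arbitrary contactomorphism $S^*M\to S^*N$.

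\begin{remark}
There is a partial answer in Floer theory. For index reasons, the Rabinowitz Floer homology of $T^*M$ depends only on $S^*M$ when $\dim M\geq4$ \cite{CFO}. The corresponding category is a punctured neighborhood of infinity in the wrapped Fukaya category \cite{GGV}, and in examples it is a cluster category \cite{BJK}. Section \ref{sec:wrap} is a sheaf-theoretic index argument of this kind, and it sees only the quotient $\Sh(M)/\Loc(M)$. The main work is to extend from this quotient to all sheaves. That step is not formal, as Theorem \ref{thm:example} shows. For the related problem of lifting objects of cluster categories, see \cite{HI}.
\end{remark}

We now state the results. Regard a coorientation-preserving contactomorphism $\chi:S^*M\to S^*N$ as a homogeneous symplectomorphism. Let $\Lambda_\chi\subseteq S^*(M\times N)$ be its twisted graph, the Legendrian of points $(-p,\chi(p))$. A sheaf is \emph{simple along} a smooth Legendrian if that Legendrian is its microsupport at infinity and its microstalks are one-dimensional.

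\begin{theorem}\label{thm:main}
Let $M$ and $N$ be closed connected manifolds of dimension $n\geq4$, and let $\chi:S^*M\to S^*N$ be a coorientation-preserving contactomorphism. Assume that $\pi_1(M)$ is not infinite virtually cyclic. Let $k$ be a field, of characteristic zero if $\pi_1(M)$ is finite. Then there is a sheaf $K$ of $k$-modules on $M\times N$, simple along $\Lambda_\chi$, such that
\[
K\circ(-):\Sh(M)\longrightarrow\Sh(N)
\]
is an equivalence and $\msi(K\circ F)=\chi(\msi(F))$ for all $F$. If $M$, $N$ and $\chi$ are real analytic, then $K$ can be taken constructible.
\end{theorem}

The theorem includes the assertion that the Maslov obstructions of $\chi$ vanish.

\begin{corollary}\label{cor:main}
In the situation of Theorem \ref{thm:main}, the following hold.
\begin{enumerate}
\item $\Sh_\Lambda(M)\simeq\Sh_{\chi(\Lambda)}(N)$ for every closed $\Lambda\subseteq S^*M$.
\item If $\Lambda$ and $\chi(\Lambda)$ are subanalytic isotropics, possibly empty, then over $k$
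\[
\wsh_\Lambda(M)\simeq\wsh_{\chi(\Lambda)}(N),\qquad
\Perf\mathcal{W}(T^*M,\Lambda)\simeq\Perf\mathcal{W}(T^*N,\chi(\Lambda)).
\]
\item The dg algebras $C^*(M;k)$ and $C^*(N;k)$ are quasi-isomorphic. If $M$ is simply connected, then $M$ and $N$ have the same rational homotopy type.
\end{enumerate}
\end{corollary}

The hypothesis on the fundamental group cannot be dropped.

\begin{theorem}\label{thm:example}
For each $n\geq4$ there is a contactomorphism of $S^*(S^1\times S^{n-1})$ for which the conclusion of Theorem \ref{thm:main} fails over every field.
\end{theorem}

The proofs are completed in Subsections \ref{ssec:proof} and \ref{ssec:example}. We do not treat $n\leq 3$, or finite fundamental groups in positive characteristic.

The proof of Theorem \ref{thm:main} begins with a doubled kernel, microsupported on the graph and a small Reeb push-off of it. We wrap the second copy for infinite time. Each closed geodesic of $M$ presents an obstruction, which vanishes for degree reasons. The result is a kernel which is invertible modulo local systems.

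It remains to correct this kernel by a local system. In the simply connected case we show that the induced equivalence of cluster categories must preserve the cotangent fiber up to shift. The ingredients are tensor products with local systems, an averaging argument at the growth rate of the loop space, and the inertness theorem of Halperin and Lemaire \cite{HL}. For infinite fundamental groups we instead move a point to infinity in the universal cover. Twisting by local systems and comparing extreme degrees are ideas from the work on nearby Lagrangians \cite{FSS,Ab,Gui}. The averaging is in the spirit of \cite{Pat}.

\section{Microlocal sheaf theory}

We write $\Sh(Y)$ for the unbounded derived category of sheaves of $k$-vector spaces, and $\Loc(Y)$ for the subcategory of locally constant objects. We use the six functors and the microsupport estimates in this setting, as in \cite[Section 2]{Kuo}. Constructible sheaves have stalks of finite total dimension, and $D$ is Verdier duality. Degrees and truncations are \emph{homological}, with $H_j=H^{-j}$, unless we say otherwise.

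\subsection{Standard facts}

\noindent\textbf{(S1) Families.} Let $I$ be an interval, $\pi:Y\times I\to Y$ the projection, and $(t,\tau)$ the coordinates on $T^*I$. A sheaf $\cF$ on $Y\times I$ with $\ms(\cF)\subseteq\{\tau\leq0\}$ has slices $F_t$ and continuation maps between them. For $a<b$,
\[
F_b=\pi_!(\cF|_{Y\times(a,b)})[1],\qquad F_a=\pi_*(\cF|_{Y\times[a,b)}),\qquad F_b=\colim_{t<b}F_t .
\]
If $\ms(\cF)$ contains no nonzero covector with zero $Y$-component, then also $F_a=\lim_{t>a}F_t$ \cite[Section 3.1]{Kuo}.

A family microsupported in the movie of a closed set under a compactly supported contact isotopy is equivalent to any one of its slices \cite[Proposition 3.12]{GKS}. If a nonnegative isotopy is supported away from $\msi(F)$, then its continuation maps are inverted by $\Hom(F,-)$ and by $\Hom(-,F)$ \cite[Section 3.3]{Kuo}. Taking $F$ to be a small linking disk shows that they are isomorphisms on microstalks away from the support of the isotopy.

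\medskip
\noindent\textbf{(S2) Twistings.} Microsheaves supported on a smooth Legendrian $\Lambda$ are local systems twisted by a map $\Lambda\to B\mathrm{Pic}(k)$ \cite{Gui,NS}. The only nonzero homotopy groups of $B\mathrm{Pic}(k)$ are $\pi_1=\ZZ$ and $\pi_2=k^\times$. A map $\theta:Y\to B\mathrm{Pic}(k)$ likewise defines twisted sheaves on $Y$, which are ordinary sheaves locally. Passing to them changes the twisting of microsheaves by the pullback of $\theta$. The constructions in this subsection are local or glued from local ones, so they apply to twisted sheaves.

\medskip
\noindent\textbf{(S3) Doubling.} Let $\Lambda\subseteq S^*Y$ be a compact analytic Legendrian and $\cL$ a rank one microsheaf on it. Let $\Lambda_t$ and $\cL_t$ be their images under a Reeb flow. For small $t>0$ there is a compactly supported constructible sheaf with microsupport $\Lambda\sqcup\Lambda_t$ at infinity, locally isomorphic to $\cL$ along $\Lambda$ and to $\cL_t[-1]$ along $\Lambda_t$. This is Guillermou's doubling \cite{Gui}, in the form given in \cite{NS,KL}.

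\medskip
\noindent\textbf{(S4) Finiteness.} Let $F$ be simple along a closed analytic Legendrian. Then $F$ is locally constant on the cells of a subanalytic triangulation. Its generization maps have finite-dimensional cones, since these cones lie in the thick subcategory generated by the microstalks \cite[Theorem 4.13]{GPS}. We use three consequences.
\begin{itemize}
\item Over a compact set, $\tau_{>C}F$ and $\tau_{<-C}F$ are locally constant for large $C$.
\item Near any point, $F$ differs from a constructible sheaf by a constant sheaf.
\item On a connected manifold, $F$ is constructible as soon as one stalk is finite-dimensional.
\end{itemize}

\subsection{Sheaves modulo local systems}

Let $L$ and $R$ be the left and right adjoints of $\Loc(Y)\subseteq\Sh(Y)$. By \cite{Kuo} they are infinite positive and negative wrapping with empty stop. Let $\cP_y$ be the local system of chains on paths starting at $y$. It corepresents the stalk at $y$ on $\Loc(Y)$. If $Y$ is oriented of dimension $n$, Verdier and Poincar\'e duality give
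\[
(LF)_y=\Gamma_c(Y;\cP_y\otimes F)[n],\qquad (RF)_y=\Hom(\cP_y,F),\qquad D(LF)=R(DF).
\]
Moreover $\Gamma_c(Y;F\otimes E)=\Gamma_c(Y;LF\otimes E)$ and $L(F\otimes E)=LF\otimes E$ for every local system $E$. The functor $L$ is convolution with the local system $Lk_\Delta$ on $Y\times Y$, whose stalk is $C_*(\Omega Y)[n]$.

Set
\[
F^+=\fib(F\to LF),\qquad F^-=\cof(RF\to F),\qquad T(F)=\cof(F^+\to F^-).
\]
Then $T(F)=\cof(RF\to LF)$ is a local system. All three depend only on the image of $F$ in $\Sh(Y)/\Loc(Y)$. For $j\in\ZZ$ we obtain a canonical representative of this image,
\begin{equation}\label{eq:rep}
F^{(j)}=\fib\big(\tau_{\geq j}T(F)\longrightarrow F^+[1]\big),\qquad\text{with}\quad LF^{(j)}=\tau_{\geq j}T(F).
\end{equation}
If $LF$ lies in degrees $\geq j$ and $RF$ lies in degrees $\leq j-2$, then $LF=\tau_{\geq j}T(F)$, and hence $F\cong F^{(j)}$.

\subsection{Kernels}

Give $M$ and $N$ real analytic structures. Approximate $\chi$ by an analytic diffeomorphism and apply Gray's argument, whose vector field is then analytic. This gives an analytic contactomorphism close to $\chi$, hence contact isotopic to it. By \cite{GKS} we may therefore assume that $\chi$ is analytic.

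Since $n\geq 4$, the map $\chi$ identifies $\pi_1(M)$ and $\pi_1(N)$ with one group $\Gamma$, and it lifts to the universal covers. Put
\[
X=(\tM\times\tN)/\Gamma .
\]
The twisted graph of the lift is a Legendrian $\widetilde\Lambda\subseteq S^*(\tM\times\tN)$. Its quotient $\Lambda\subseteq S^*X$ is compact and maps isomorphically to $\Lambda_\chi$. Let $Z\subseteq\tM\times\tN$ be the front of $\widetilde\Lambda$. It is $\Gamma$-cocompact, so it is proper over both factors.

We orient $\tM$ and $\tN$. For a sheaf $K$ on $\tM\times\tN$, write $K_x$ for its restriction to $\{x\}\times\tN$, and put $K^*=\sHom(K,k[n])$. We regard $K^*$ as a kernel from $\tN$ to $\tM$. The traces along the two projections define evaluation maps
\begin{equation}\label{eq:ev}
K\circ K^*\longrightarrow k_{\Delta_{\tN}},\qquad K^*\circ K\longrightarrow k_{\Delta_{\tM}} .
\end{equation}

\begin{lemma}\label{lem:kernel}
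Let $K$ be simple along $\widetilde\Lambda$.
\begin{enumerate}
\item Convolution with $K$ moves the microsupport at infinity into its image under $\chi$. The convolution of $K$ with a locally constant sheaf or kernel is locally constant.
\item We have $K\circ Lk_\Delta\cong LK\cong Lk_\Delta\circ K$. Hence $(LK)_x=L(K_x)$ and $K\circ LF=L(K\circ F)$. If $\Gamma$ is finite, then also $(RK)_x=R(K_x)$.
\item The cones of the maps \eqref{eq:ev} are locally constant.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) No point of $\widetilde\Lambda$ has a vanishing component, so this is the usual estimate for convolution. To arrange properness, exhaust the variable of integration by relatively compact open sets. Locally in the remaining variables, $K$ is locally constant near their boundaries once they are large, so the boundaries contribute nothing.

(2) The sheaf $Lk_\Delta\circ K$ is the value on $K$ of the left adjoint to the inclusion of sheaves which are locally constant along $\tN$. It is locally constant by (1), so it equals $LK$. The other variable is symmetric. In the compact case the same estimate applies to the right adjoint. That adjoint commutes with $!$-restriction to $\{x\}\times\tN$, and this restriction is noncharacteristic.

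(3) By (1), the cones are microsupported on the conormal of the diagonal and the zero section. So it suffices to see that convolution with them is microlocally zero away from the zero section. If $K$ is constructible, then $K^*\circ(-)$ is right adjoint to $K\circ(-)$, and the first evaluation is the counit. It is microlocally invertible by \cite[Theorem 7.2.1]{KS}. In general the question is local near a point of $\widetilde\Lambda$ \cite[Section 7.1]{KS}, and there we may replace $K$ by a constructible sheaf, by (S4). Exchanging the factors treats the second evaluation.
\end{proof}

\section{Wrapping through Reeb chords}\label{sec:wrap}

The projection $\Lambda\cong S^*N\to N$ is $3$-connected. By (S2) there is a twisting $\theta$ on $N$ such that $\Lambda$ carries a rank one microsheaf $\cL$ twisted by $\theta$. In this section all sheaves are twisted by the pullback of $\theta$. We prove the following.

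\begin{proposition}\label{prop:exist}
There is a twisted sheaf on $X$ which is simple along $\Lambda$.
\end{proposition}

Its stalks will usually be infinite-dimensional.

\subsection{The degree of a chord}

Fix an analytic Riemannian metric on $M$. Choose a positive homogeneous Hamiltonian $H$ on $M\times N$ which equals $|p|$ near the hypersurface $\{(p,q):|p|=|\chi^{-1}(q)|\}$, and pull it back to $X$. This hypersurface is invariant and contains $\Lambda$. On it the flow is the geodesic flow in $p$, and it fixes $q$.

Let $\Lambda_t$ and $\cL_t$ be the images of $\Lambda$ and $\cL$ under the flow. Call $T>0$ a \emph{chord length} if $\Lambda_T$ meets $\Lambda$. Chord lengths are lengths of closed geodesics of an analytic metric, so they form a discrete subset of $[0,\infty)$.

\begin{lemma}\label{lem:model}
Let $W_t$ be the kernel quantizing the geodesic flow on a covering of a closed Riemannian $m$-manifold. For $T>0$, the sheaf $\mhom(W_T,k_\Delta)$ lies in cohomological degrees $\geq m-1$ away from the zero section.
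\end{lemma}

\begin{proof}
For small $\epsilon>0$ we have $W_{-\epsilon}=k_{\{d\leq\epsilon\}}$, and locally $W_\epsilon=k_{\{d<\epsilon\}}[m]$ \cite[Examples 3.10, 3.11]{GKS}. For $t>0$, the kernel $W_{-t}$ is a convolution of kernels of the first kind, so it lies in cohomological degrees $\geq0$.

Take $\epsilon<T$ and apply $W_{\epsilon-T}$ to both arguments. This identifies our sheaf with $\mhom(W_\epsilon,W_{\epsilon-T})$. Let $S$ be the hypersurface $\{d=\epsilon\}$. Along its microsupport, $W_\epsilon$ is locally isomorphic to $k_S[m-1]$. So the stalks in question are those of $\mu_S(W_{\epsilon-T})[1-m]$. The stalks of $\mu_S$ are filtered colimits of local cohomology groups \cite[Theorem 4.3.2]{KS}, which gives the bound.
\end{proof}

\begin{lemma}\label{lem:degree}
For $T>0$, the sheaf $\mhom(\cL_T,\cL)$ lies in cohomological degrees $\geq n-1$.
\end{lemma}

\begin{proof}
Let $(p,q)\in\Lambda\cap\Lambda_T$. Near the base point of $q$, identify $X$ with $\tM\times N$ and trivialize $\theta$. The germ of $\cL$ at $(p,q)$ is represented by a kernel $K_q$ which quantizes $\chi$ over a neighborhood of $q$ \cite[Section 7.2]{KS}. The flow fixes $q$. So along the whole chord, $\cL_t$ is represented by the result of applying $W_t$ to $K_q$ in the first variable.

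It follows that the quantized contact transformation defined by $K_q$, acting in the second variable, takes the pair $(W_T,k_\Delta)$ to the pair $(\cL_T,\cL)$ near $(p,q)$. It preserves $\mhom$ by \cite[Theorem 7.2.1]{KS}, so Lemma \ref{lem:model} applies.
\end{proof}

\subsection{Crossing a chord}

Let $\Lambda^{\mathrm{mov}}\subseteq S^*(X\times\RR)$ be the movie of the Legendrians $\Lambda_t$, on which $\tau=-H<0$. For fixed $a$, let $\Lambda_a\times0$ be the constant movie, on which $\tau=0$. The next lemma is a localized form of the Sato--Sabloff sequence of \cite{KL}.

\begin{lemma}\label{lem:cross}
Let $I$ be an open interval containing exactly one chord length $T$. Suppose that $\Lambda_a$ is disjoint from $\Lambda$ and from $\Lambda_t$ for $t\in I$. Let $\cG$ be a sheaf on $X\times I$ with $\msi(\cG)\subseteq(\Lambda_a\times0)\cup\Lambda^{\mathrm{mov}}$, and let $F$ be a sheaf on $X$ with $\msi(F)\subseteq\Lambda\cup\Lambda_a$. Assume that $F$ and the slices $G_t$ are constructible with compact support. Then for $b<T<c$ in $I$ there is a fiber sequence
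\[
\Hom(G_c,F)\longrightarrow\Hom(G_b,F)\longrightarrow\Gamma\big(\Lambda\cap\Lambda_T;\mhom(G_T,F)\big).
\]
\end{lemma}

\begin{proof}
Sato's triangle \cite[Sections 4.3, 4.4]{KS} reads
\[
\Gamma_c\big(X;\sHom(G_t,k)\otimes F\big)\longrightarrow\Hom(G_t,F)\longrightarrow\Gamma\big(S^*X;\mhom(G_t,F)\big).
\]
The linear dual of the first term is $\Hom(F,G_t\otimes\omega_X)$.

On either side of $T$, the family $G_t$ is induced by an isotopy supported away from $\msi(F)$. So by (S1), both $\Hom(G_t,F)$ and $\Hom(F,G_t\otimes\omega_X)$ are constant on each side. Since $G_T=\colim_{t<T}G_t$, we get $\Hom(G_T,F)=\Hom(G_b,F)$. Since $G_T=\lim_{t>T}G_t$, the map $G_T\to G_c$ induces an isomorphism on the first terms of the triangles.

The third term is supported on $\Lambda_a$ for $t=c$, and on $\Lambda_a\sqcup(\Lambda\cap\Lambda_T)$ for $t=T$. The map $G_T\to G_c$ is a microlocal isomorphism along $\Lambda_a$. Taking cones gives the result.
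\end{proof}

\subsection{Infinite wrapping}

\begin{proof}[Proof of Proposition \ref{prop:exist}]
We first construct a sheaf $\cF$ on $X\times(0,\infty)$ with
\[
\msi(\cF)=(\Lambda\times0)\sqcup\Lambda^{\mathrm{mov}},
\]
whose slices are constructible and compactly supported. It will be locally isomorphic to $\cL$ along the first component, and to the family $\cL_t[-1]$ along the second. Both components are smooth and connected, so these local types propagate from small $t$.

On an interval without chord lengths, the motion of $\Lambda_t$ extends to a compactly supported isotopy which is the identity near $\Lambda$. So (S3) and (S1) define $\cF$ up to the first chord length, and extend it from any slice up to the next one. Such an extension preserves compact support. It preserves constructibility by (S4), since for a short time the stalk at a point off the fronts does not change.

Suppose that $\cF$ is defined for $t<T$, where $T$ is a chord length. Choose $a<b<T<c$ so that $c-a$ is less than the shortest chord length, and $T$ is the only chord length in $[a,c]$. On $X\times(a,T)$ the continuation maps give a fiber sequence
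\[
\pi^*F_a\longrightarrow\cF\longrightarrow\cG .
\]
The first map is a microlocal isomorphism along $\Lambda\times0$, by (S1). Hence $\msi(\cG)\subseteq(\Lambda_a\times0)\cup\Lambda^{\mathrm{mov}}$. Since $\Lambda_t$ avoids $\Lambda_a$ for $a<t\leq c$, the family $\cG$ extends past $c$.

By adjunction and (S1), morphisms $\cG\to\pi^*F_a[1]$ over $(a,s)$ are classified by $H^1\Hom(G_s,F_a)$. So the connecting morphism, restricted to $(a,b)$, is a class in $H^1\Hom(G_b,F_a)$. By Lemma \ref{lem:cross}, the obstruction to extending it over $(a,c)$ lies in
\[
H^1\big(\Lambda\cap\Lambda_T;\mhom(G_T,F_a)\big).
\]
The coefficient sheaf is locally $\mhom(\cL_T,\cL)[1]$. By Lemma \ref{lem:degree} it lies in cohomological degrees $\geq n-2\geq2$, so the obstruction vanishes.

The fiber of the extended morphism agrees with $\cF$ over $(a,b)$, and we glue the two there. The new sheaf could also have microsupport on $\Lambda_a\times0$. But its microstalk along this connected Legendrian is locally constant and vanishes for $t<b$, so it vanishes everywhere. This extends $\cF$ past $T$. Since chord lengths are discrete, we obtain $\cF$ for all $t>0$.

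Now put
\[
K=\colim_{t\to\infty}F_t=\pi_!\big(\cF\otimes k_{X\times(1,\infty)}\big)[1].
\]
We use the estimate for nonproper direct images along $\RR$ \cite[Theorem 1.16]{GS}. It says that each $\xi\in\ms(K)$ is a limit of covectors $\xi_j$, where $(\xi_j,t_j,\tau_j)$ lies in the microsupport of the integrand and $\tau_j\to0$. If $\xi_j$ is nonzero and not in $\Lambda$, then $\tau_j\leq-H(\xi_j)$. Hence $\msi(K)\subseteq\Lambda$.

Finally, let $a>0$ be small, and let $\cG=\cof(\pi^*F_a\to\cF)$ on $X\times(a,\infty)$. Its microstalk along $\Lambda\times0$ vanishes for $t$ near $a$, hence for all $t$. The same estimate then gives $\msi(\cof(F_a\to K))\subseteq\Lambda_a$. So $K$ is microlocally isomorphic to $F_a$ along $\Lambda$, and it is simple there.
\end{proof}

\section{The cluster category}\label{sec:cluster}

In this section $M$ and $N$ are simply connected and $k$ has characteristic zero. We assume given an untwisted \emph{constructible} sheaf $K$ on $M\times N$, simple along $\Lambda_\chi$.

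\subsection{Definition}

Let $\Loc^f(N)$ be the category of local systems whose stalks have finite total dimension. It is contained in $\Loc(N)^c=\wsh_\varnothing(N)$, and we set
\[
\cD_N=\Loc(N)^c/\Loc^f(N).
\]
Tensor products with objects of $\Loc^f(N)$ act on $\cD_N$. By the theory of minimal models, a compact local system $E$ is an iterated extension of shifts of $\cP_y$, in which $\cP_y[j]$ occurs $\dim H_j(N;E)$ times.

Write $[Y,Y']_j=\Hom_{\cD_N}(Y[j],Y')$, and let $P$ be the image of $\cP_y$. The algebra $C_*(\Omega N)$ is connective, smooth and $n$-Calabi--Yau \cite{BD}. So the theorem of Amiot and Guo \cite{Am}, \cite[Theorem 2.2]{Guo} applies, and gives (D1) and (D2) below.

\begin{itemize}
\item[(D1)] The spaces $[Y,Y']_j$ are finite-dimensional. Composition followed by a trace is a perfect pairing between $[Y,Y']_j$ and $[Y',Y]_{1-n-j}$.
\item[(D2)] If $[P,Y]_j=0$ for $2-n\leq j\leq-1$, then $Y$ is a retract of a sum of copies of $P$.
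\item[(D3)] We have $[P,P]_j=H_j(\Omega N)$ for $j\geq2-n$. In particular $[P,P]_0=k$, and $[P,P]_j=0$ for $2-n\leq j\leq -1$. For a compact local system $E$, we have $[P,E]_j=H_j(E_y)$ for $j\gg0$.
\end{itemize}
To see (D3), note that morphisms out of $P$ in the quotient are computed by $\colim_m\Hom(\tau_{\geq m}\cP_y,-)$, and that $\Hom(k_N,\cP_y)=k[-n]$.

Convolution with $K$ preserves finite rank local systems. It preserves compact ones, because $K\circ\cP_x=L(K_x)[-n]$ and $K_x$ is constructible. The same holds for $K^*$. The cones of the evaluations \eqref{eq:ev} are local systems of finite rank. So $K$ induces an equivalence $\cD_M\simeq\cD_N$, with inverse induced by $K^*$.

We identify the two categories and call them $\cD$. Let $Q$ be the image of $\cP_x$. Both $P$ and $Q$ generate $\cD$, both satisfy (D2) and (D3), and both $\Loc^f(M)$ and $\Loc^f(N)$ act on $\cD$. Every statement below has a symmetric version with $(N,P)$ and $(M,Q)$ exchanged.

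\begin{theorem}\label{thm:rigid}
The object $Q$ is isomorphic to a shift of $P$.
\end{theorem}

\subsection{Tensoring with local systems}

Put $a_j=\dim H_j(\Omega N)$ and $b_j=\dim H_j(\Omega M)$. Let $E_d=\tau_{\leq d}\cP_y\in\Loc^f(N)$.

\begin{lemma}\label{lem:retract}
If a nonzero element $c\in[P,P]_d$ with $d\geq0$ factors as $P[d]\to Y\to P$, then $P[d]$ is a retract of $Y\otimes E_d$.
\end{lemma}

\begin{proof}
For any local system $E$, the projection formula gives $\cP_y\otimes E\cong\cP_y\otimes E_y$, where $E_y$ is the stalk. So $P\otimes E_d$ is the sum of the objects $P[i]^{a_i}$ for $0\leq i\leq d$. Represent $c$ by an endomorphism of $\cP_y$. On $H_*(N;\cP_y\otimes E_d)=H_{\leq d}(\Omega N)$, the map $c\otimes E_d$ acts as the monodromy of $c$, up to the antipode. It therefore sends $1$ to a nonzero class of degree $d$. So some matrix entry $P[d]\to P[d]$ of $c\otimes E_d$ is a nonzero scalar. This entry factors through $Y\otimes E_d$.
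\end{proof}

\begin{lemma}\label{lem:mono}
Theorem \ref{thm:rigid} holds if $H^*(N;k)$ or $H^*(M;k)$ is generated by one element.
\end{lemma}

\begin{proof}
Suppose that $H^*(N;k)$ has a single generator, of degree $d$. If $d=n$, then $H_*(\Omega N)=k[u]$. Otherwise $2\leq d\leq n/2$, and $H_*(\Omega N)$ is the tensor product of $k[u]$ with an exterior algebra on a class of degree $d-1$. In either case the cone of $u$ has finite rank, so $u$ is invertible in $\cD$.

Choose a nonzero $\phi\in[P,Q]_*$. By (D1) there is $\psi$ with $\psi\phi\neq0$. After multiplying by a power of $u$, we may assume that $\psi\phi$ has degree $0$, or degree $d-1$ in the second case. By Lemma \ref{lem:retract}, a shift of $P$ is a retract of $Q$ or of $Q\otimes E_{d-1}$. The latter is an extension of $Q$ by $Q[d-1]$, classified by an element of $[Q,Q]_{-d}$. This group vanishes by (D3), since $d\leq n-2$. As $[P,P]_0=[Q,Q]_0=k$, the lemma follows.
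\end{proof}

From now on, neither cohomology ring is generated by one element. We use two results of rational homotopy theory, for $M$ and likewise for $N$.

\begin{itemize}
\item[(R1)] The map $H_*(\Omega(M\setminus\{x\}))\to H_*(\Omega M)$ is surjective \cite{HL}; see also \cite[Theorem 9.2]{Th}.
\item[(R2)] The homotopy Lie algebra of $M$ has at least two independent elements of even degree \cite{VS}.
\end{itemize}
By the Milnor--Moore and Poincar\'e--Birkhoff--Witt theorems, (R2) has two consequences. First, the numbers $b_j$ are unbounded, so $Q\not\cong Q[j]$ for $j\neq0$. Second, there are elements of $H_*(\Omega M)$ of arbitrarily large degree which are neither left nor right zero divisors.

\begin{lemma}\label{lem:inert}
Let $E\in\Loc^f(N)$ and $e_i=\dim H_i(E_y)$. Then for $m\gg0$,
\[
\dim[Q,Q\otimes E]_m=\sum_ie_i\,b_{m-i}.
\]
\end{lemma}

\begin{proof}
Fix a point $x'\neq x$ near $x$. For a sheaf $G$ on $M$ which is locally constant away from $x$, let $V(G)=\fib(G_x\to G_{x'})$. The functor $V$ vanishes on local systems, and $V(k_x)=k$. By (R1) there are cycles $\sigma$ in $\Omega(M\setminus\{x\})$ which map to a homogeneous basis of $H_*(\Omega M)$. Apply the monodromy of $\sigma$ to $G_{x'}$, followed by $G_{x'}\to V(G)[1]$. This defines an exact functor
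\[
U(G)=\fib\Big(G_{x'}\longrightarrow\prod_\sigma V(G)[1-|\sigma|]\Big).
\]

We claim that the natural map $(RG)_{x'}=U(RG)\to U(G)$ is an isomorphism for constructible $G$. Since $M\setminus\{x\}$ is simply connected, such sheaves are generated by $k_M$ and $k_x$. The claim is clear for $k_M$. For $k_x$, let $G'=\fib(Rk_x\to k_x)$. Then $G'_{x'}=C^*(\Omega M)$ and $V(G')[1]=k$, and the map defining $U(G')$ is evaluation on the basis $\sigma$. So $U(G')=0$, which proves the claim.

Apply the claim to $DG$ and use $D(LG)=R(DG)$. Since $G_{x'}$ is bounded, we get
\begin{equation}\label{eq:high}
H_m\big((LG)_{x'}[-n]\big)\cong\bigoplus_iH_{m-i}(\Omega M)\otimes H_i\big(V(DG)^\vee\big)\qquad(m\gg0).
\end{equation}

Now take $G_E=K^*\circ(K_x\otimes E)$. By Lemma \ref{lem:kernel}, it is constructible and locally constant away from $x$, and $LG_E[-n]$ represents $Q\otimes E$ in $\cD_M$. For $E=k_N$, it differs from $k_x$ by a local system. So the exact functor $E\mapsto V(DG_E)^\vee$ sends $k_N$ to $k$. By induction on the Postnikov tower of $E$, its value on $E$ has Betti numbers $e_i$. The lemma follows from \eqref{eq:high} and (D3).
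\end{proof}

The dimensions in Lemma \ref{lem:inert} are additive in the Postnikov triangles of $E$. So for $m\gg0$, the functor $[Q,Q\otimes-]_m$ takes these triangles to short exact sequences. The same holds for $[Q\otimes-,Q]_m$, since $[Q\otimes E,Q]_m=[Q,Q\otimes E^\vee]_m$.

Call a homogeneous element of $[Q,Q]_*$ or $[P,P]_*$ \emph{positive} if it is nonzero and has degree $\geq0$.

\begin{lemma}\label{lem:detect}
Let $E\in\Loc^f(N)$.
\begin{enumerate}
\item Suppose that $E$ lies in degrees $\leq d$. If $g\in[Q,Q\otimes E]_j$ is nonzero and $j>d+1-n$, then $\psi g$ is positive for some $\psi\in[Q\otimes E,Q]_*$.
\item Suppose that $E$ lies in degrees $\geq0$. If $g\in[Q\otimes E,Q]_j$ is nonzero and $j>1-n$, then $g\psi$ is positive for some $\psi\in[Q,Q\otimes E]_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $i\leq d$ be minimal such that the image of $g$ in $Q\otimes\tau_{\leq i}E$ is nonzero. This image lifts to a nonzero map to the layer $Q[i]^{e_i}$. Some component $c\in[Q,Q]_{j-i}$ of the lift is nonzero. Since $j-i>1-n$, it is positive by (D3). Choose $u\in H_*(\Omega M)$ of large degree with $uc\neq0$. By the exactness just noted, the composite of $u$ with the projection to that component extends from the layer to $Q\otimes\tau_{\leq i}E$. Pulling back to $Q\otimes E$ gives $\psi$ with $\psi g=uc$.

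(2) This is dual. Let $i\geq0$ be maximal such that $g$ is nonzero on $Q\otimes\tau_{\geq i}E$. It descends to the layer $Q[i]^{e_i}$, where it has a nonzero component $c$ of degree $j+i>1-n$. Choose $u$ of large degree with $cu\neq0$, and lift it from the layer to $Q\otimes\tau_{\geq i}E$.
\end{proof}

\subsection{Averaging}

\begin{proposition}\label{prop:trace}
Some positive element of $[Q,Q]_*$ factors through a shift of $P$.
\end{proposition}

\begin{proof}
We first show that $Q\otimes E_d$ is close to a sum of shifts of $P$. The local system $\widetilde Q=K\circ\cP_x$ is an iterated extension of $\ell$ objects $\cP_y[j]$ with $|j|\leq c$, for some $\ell$ and $c$. Let $V_d=H_{\leq d-c}(\widetilde Q_y)$. Since $\widetilde Q\otimes\cP_y\cong\cP_y\otimes\widetilde Q_y$, there is a map
\[
f_d:\cP_y\otimes V_d\longrightarrow\widetilde Q\otimes\cP_y\longrightarrow\widetilde Q\otimes E_d .
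\]
The homology of $N$ with coefficients in $\widetilde Q\otimes\tau_{>d}\cP_y$ lies in degrees $>d-c$. So $f_d$ is an isomorphism on $H_j(N;-)$ for $j\leq d-c$. The remaining homology of $\widetilde Q\otimes E_d$ lies in degrees $d-c<j\leq d+c$, and has total dimension at most $\ell\sum_{d-2c<i\leq d}a_i$. Hence the cone of $f_d$ is an iterated extension of at most that many objects $P[j]$, with $|j-d|\leq c$.

Suppose that for some $d$, the map $[Q,f_d]_m$ is nonzero for arbitrarily large $m$. Then some nonzero element of $[Q,Q\otimes E_d]_m$, with $m$ large, factors through a shift of $P$. Lemma \ref{lem:detect}(1) finishes the proof in this case.

Suppose instead that for every $d$, the map $[Q,f_d]_m$ vanishes for $m\gg0$. Then $[Q,Q\otimes E_d]_m$ injects into $[Q,\cof f_d]_m$. Since $P$ lies in the thick subcategory generated by $Q$, the dimension of $[Q,P]_j$ is at most a constant times a sum of the $b_i$ over a fixed window around $j$, for large $j$. With Lemma \ref{lem:inert}, this gives a constant $C$, independent of $d$, such that
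\begin{equation}\label{eq:ineq}
\sum_{i\leq d}a_i\,b_{m-i}\;\leq\;C\sum_{|i-d|\leq C}a_i\sum_{|j-d|\leq C}b_{m-j}\qquad\text{for all }m\geq m_0(d).
\end{equation}

The sequences $a_j$ and $b_j$ grow at most exponentially and are not eventually zero. Each is bounded by window sums of the other, because $P$ and $Q$ generate each other. So their generating series have a common radius of convergence $r\in(0,1]$. Put $\alpha_j=a_jr^j$ and $\beta_j=b_jr^j$. Then
\[
\limsup\alpha_j^{1/j}=\limsup\beta_j^{1/j}=1 .
\]
After multiplication by $r^m$, the inequality \eqref{eq:ineq} holds for $\alpha$ and $\beta$, with a new constant $C'$ in front.

Fix $d$ and $\epsilon>0$, and let $B(s)=\sum_j\beta_je^{-\epsilon|j-s|}$. This sum is finite, and $B(s\pm1)\leq e^{\epsilon}B(s)$. Multiply the inequality by $e^{-\epsilon|m-s|}$ and sum over $m\geq m_0(d)$. As $s\to\infty$ we obtain
\[
\sum_{i\leq d}\alpha_i\,B(s-i)\;\leq\;C'\sum_{|i-d|\leq C}\alpha_i\sum_{|j-d|\leq C}B(s-j)+O(e^{-\epsilon s}).
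\]
There are arbitrarily large $s$ with $B(s)\geq\beta_s\geq e^{-\epsilon s/2}$. Divide by $B(s)$, let $s\to\infty$ along these values, and then let $\epsilon\to0$. Writing $S_d=\sum_{i\leq d}\alpha_i$, we find
\[
S_d\leq C''\,(S_{d+C}-S_{d-C-1})\qquad\text{for all }d\geq0,
\]
with $C''$ independent of $d$. Thus $S_{d+C}\geq(1+1/C'')S_{d-C-1}$. So $S_d$ grows exponentially, which contradicts $\limsup\alpha_j^{1/j}=1$.
\end{proof}

\subsection{Rigidity of the cotangent fiber}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Let $\phi\in[Q,P]_*$ be homogeneous. Say that $\phi$ is \emph{$Q$-detected} if $\psi\phi$ is positive for some $\psi\in[P,Q]_*$. Say that it is \emph{$P$-detected} if $\phi\psi$ is positive for some such $\psi$. By Proposition \ref{prop:trace} and its symmetric version, elements of both kinds exist.

\emph{Step 1: every $P$-detected element is $Q$-detected.} Since a $P$-detected element exists, Lemma \ref{lem:retract} makes a shift of $P$ a retract of $Q\otimes E$ for some $E\in\Loc^f(N)$. By Lemma \ref{lem:detect}(1), every nonzero element of $[Q,P]_*$ of large degree is $Q$-detected. Now suppose that $\phi\psi$ is positive. There is $u\in H_*(\Omega N)$ of large degree with $u\phi\psi\neq0$. Then $u\phi$ is $Q$-detected, and therefore so is $\phi$.

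\emph{Step 2: if there is a $Q$-detected element of degree $j$, then every nonzero element of degree $>j+1-n$ is $Q$-detected.} By the symmetric version of Lemma \ref{lem:retract}, the object $Q[j]$ is a retract of $P\otimes E'$, where $E'\in\Loc^f(M)$ lies in degrees $\geq0$. So a nonzero element of $[Q,P]_i$ extends to a nonzero element of $[P\otimes E',P]_{i-j}$. If $i-j>1-n$, the symmetric version of Lemma \ref{lem:detect}(2) shows that it is $P$-detected. Now apply Step 1.

\emph{Step 3: some nonzero element is not $Q$-detected.} Let $\psi\phi$ be positive. By (D1) there is $\nu\in[Q,Q]_*$ of negative degree with $\psi\phi\nu\neq0$. Thus $\phi\nu\neq0$. Suppose that $\psi'\phi\nu$ were positive, of degree $d$. It factors as $Q[d]\to Q[j]\to Q$, where $j=d-\deg\nu>d$. By Lemma \ref{lem:retract} for $M$, the object $Q[d]$ would be a retract of a sum of objects $Q[j+i]$ with $i\geq0$. Then $Q[d]\cong Q[j+i]$ for some $i\geq0$, which (R2) excludes.

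By Steps 2 and 3, the degrees of $Q$-detected elements are bounded below. Let $j$ be the least one. Step 2 gives $[Q,P]_i=0$ for $j+2-n\leq i\leq j-1$. By (D2), the object $P$ is a retract of a sum of copies of $Q[j]$. Since $[P,P]_0=[Q,Q]_0=k$, we conclude that $P\cong Q[j]$.
\end{proof}

\section{The invertible kernel}

We return to general $M$ and $N$. The Legendrian $-\Lambda$ is the twisted graph of the conjugate of $\chi$ by the antipodal maps. So Proposition \ref{prop:exist} gives a twisted sheaf $J$ on $X$ which is simple along $-\Lambda$. Put $K=J^*$. It is simple along $\Lambda$, and it is twisted by the pullback of some $\theta:N\to B\mathrm{Pic}(k)$. We use the same letters for the pullbacks of $J$ and $K$ to $\tM\times\tN$.

By Lemma \ref{lem:kernel}, the map $J^+\circ K^+\to k_\Delta$ has locally constant cone, and $L(J^+\circ K^+)=0$. Hence $J^+\circ K^+\cong k_\Delta^+$. Taking stalks gives
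\begin{equation}\label{eq:pair}
\Gamma_c\big(\tN;K^+_x\otimes J^+_{x'}\big)\cong C_*(\Omega\tM)[n-1]\qquad\text{for }x\neq x'.
\end{equation}
This argument applies $L$ only in the untwisted variable $\tM$, so it is valid for any $\theta$.

If $\theta$ is nontrivial on $\tN$, then its holonomy over some $2$-sphere is a scalar different from $1$. In that case there is no nonzero twisted local system on $\tN$ or $\tM\times\tN$, with values in any $k$-linear abelian category. If $\theta$ is trivial on $\tN$, then $K$ is an ordinary sheaf on $\tM\times\tN$. Its stalks satisfy $K_{\gamma z}\cong K_z[\mu(\gamma)]$ for a homomorphism $\mu:\Gamma\to\ZZ$, the Maslov class.

\begin{proposition}\label{prop:normal}
Under the hypotheses of Theorem \ref{thm:main}, the twisting $\theta$ is trivial on $\tN$ and $\mu=0$. Moreover there is $j\in\ZZ$ such that the representative $K_0=K^{(j)}$ of \eqref{eq:rep} has the following properties.
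\begin{enumerate}
\item It is constructible, and its support in $\tM\times\tN$ is $\Gamma$-cocompact.
\item The lowest homology sheaf of $LK_0$ has rank one.
\item Both evaluation maps \eqref{eq:ev} for $K_0$ are isomorphisms.
\end{enumerate}
\end{proposition}

\subsection{Finite fundamental group}

Here $\mu=0$ automatically, and $Y=\tM\times\tN$ is closed and simply connected.

\begin{lemma}\label{lem:finite}
The twisting $\theta$ is trivial on $\tN$, and $K$ is isomorphic modulo local systems to a constructible sheaf on $Y$.
\end{lemma}

\begin{proof}
By (S4) we may assume that $K$ is bounded. Let $\mathcal{C}$ be the abelian category of vector spaces modulo finite-dimensional ones. By (S4) again, each cohomology sheaf $\mathcal{H}^iK$ defines a twisted local system on $Y$ with values in $\mathcal{C}$.

If $\theta$ were nontrivial on $\tN$, these local systems would vanish, and so would all ordinary twisted local systems. Then $K=K^+$ would be constructible, and likewise $J=J^+$. This contradicts \eqref{eq:pair}, since $H_*(\Omega\tM)$ is infinite-dimensional.

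So the local systems are untwisted, hence constant. Sections over $Y$ are a finite limit over the cells of a triangulation, and the functor to $\mathcal{C}$ is exact. Therefore $V=\Gamma(Y;\mathcal{H}^iK)$ maps to each stalk of $\mathcal{H}^iK$ with finite-dimensional kernel and cokernel.

Suppose inductively that the cohomological truncation $\tau^{<i}K$ is constructible. The obstruction to lifting $V_Y\to\mathcal{H}^iK$ to a map $V_Y[-i]\to K$ is a linear map from $V$ to the finite-dimensional space $H^{i+1}(Y;\tau^{<i}K)$. Replace $V$ by its kernel, and replace $K$ by the cone of the lift. Now $\tau^{\leq i}K$ is constructible, and the higher cohomology sheaves are unchanged. The process ends after finitely many steps.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:normal} for finite $\Gamma$]
The sheaves $K^{(j)}$ depend only on $K$ modulo local systems. So we may assume that $K$ is constructible on $Y$, and apply Theorem \ref{thm:rigid} to $\tM$ and $\tN$. After shifting $K$, it gives $L(K_x)\cong\cP_y[n]$ in $\cD_{\tN}$. This isomorphism is a zigzag of maps whose cones have finite rank.

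Each step of the zigzag can be realized on constructible sheaves. Given $E\to LF$, take the fiber product $F\times_{LF}E$. Given $LF\to E$ with finite rank fiber $E'$, lift $E'\to LF$ to $F$ and take the cone. The lift exists because $\Hom(E',F^+)=\Gamma_c(\tN;E'^\vee\otimes F^+)=0$. We obtain a constructible sheaf $G$, isomorphic to $K_x$ modulo local systems, with $LG\cong\cP_y[n]$.

Now $\Gamma(\tN;G)=k$, so $\Gamma(\tN;DG)=k$. The compact local system $L(DG)$ therefore has one-dimensional homology, in degree $n$, and it must be $\cP_y[n]$. Hence $RG=D(L(DG))$ lies in degrees $\leq0$. By the criterion after \eqref{eq:rep}, we have $G\cong G^{(n)}$.

Put $K_0=K^{(n)}$. Lemma \ref{lem:kernel}(2) gives $(K_0)_x\cong G$. This proves (2), and it proves (1) by (S4).

For (3), we have $K_0\circ\cP_x\cong\cP_y$. The induced map $H_*(\Omega\tM)\to H_*(\Omega\tN)$ is an isomorphism by (D3), since $K_0$ induces an equivalence of cluster categories. So $K_0$ induces an equivalence $\Loc(\tM)\simeq\Loc(\tN)$. Its right adjoint is $K_0^*\circ(-)$, and the counit is evaluation.

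The cone of $K_0\circ K_0^*\to k_\Delta$ is thus a local system whose convolution with $\cP_y$ vanishes. So it is zero. It follows that $K_0^*$ also induces an equivalence on local systems. Since $K_0^{**}=K_0$, the same argument treats the other evaluation.
\end{proof}

\subsection{Infinite fundamental group}

A \emph{ray} is a proper path $\rho:[0,\infty)\to\tM$. Let $Z_\rho\subseteq\tN$ be the closed set of points $y$ such that $(\rho(s),y)\in Z$ for some $s$. Two rays which are far enough apart have disjoint sets $Z_\rho$.

Let $K_\rho$ be the pullback of $K^+$ to $[0,\infty)\times\tN$, and let $\pi$ be the projection to $\tN$. Put
\[
A=\pi_!K_\rho,\qquad B=\pi_*(K_\rho\otimes k_{(0,\infty)}),\qquad S=\pi_*K_\rho .
\]
Locally on $\tN$, the sheaf $K_\rho$ is constant for large $s$. So there are fiber sequences
\[
A\to S\to E_\rho,\qquad B\to S\to K^+_{\rho(0)},
\]
where $E_\rho$ is a local system. Its stalk at $y$ is the stalk of $K^+$ at $(\rho(s),y)$ for large $s$. Both $A$ and $B$ are supported in $Z_\rho$. By Lemma \ref{lem:kernel}(2), we have $LA=0$ and $LK^+_{\rho(0)}=0$. Hence $LB\cong E_\rho$.

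We use primes for the corresponding objects built from $J^+$ and a ray $\rho'$.

\begin{lemma}\label{lem:rays}
If $Z_\rho\cap Z_{\rho'}=\varnothing$, then $C_*(\tN;E_\rho\otimes E'_{\rho'})\cong C_*(\Omega\tM)[2n-2]$.
\end{lemma}

\begin{proof}
Write $\langle F,F'\rangle=\Gamma_c(\tN;F\otimes F')$. This vanishes if one argument is a local system and the other is killed by $L$. Let $F=K^+_{\rho(0)}$ and $F'=J^+_{\rho'(0)}$.

Outside $Z_\rho$ we have $F\cong S\cong E_\rho$. This holds in particular on the supports of $A'$ and $B'$. So $\langle F,A'\rangle=\langle E_\rho,A'\rangle=0$. Also $\langle F,E'_{\rho'}\rangle=0$, and therefore $\langle F,S'\rangle=0$. It follows that
\[
\langle F,F'\rangle\cong\langle F,B'\rangle[1]\cong\langle E_\rho,B'\rangle[1]\cong\langle E_\rho,E'_{\rho'}\rangle[1].
\]
Now apply \eqref{eq:pair} and Poincar\'e duality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:normal} for infinite $\Gamma$]
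The manifold $\tM$ contains a geodesic line. Two sufficiently distant tails of it satisfy the hypothesis of Lemma \ref{lem:rays}. So some $E_\rho$ is nonzero, and $\theta$ is trivial on $\tN$.

\emph{Boundedness.} Extend $\mu$ to a coarsely Lipschitz function on $\tM$ using a fundamental domain. We claim that $E_\rho$ is bounded below if $\mu$ is bounded below along $\rho$. The restriction of $K^+$ to $\tM\times\{y\}$ is locally constant outside the set $Z^y=\{x:(x,y)\in Z\}$, whose diameter is uniformly bounded. By (S4) and equivariance, this restriction differs by local systems from a sheaf whose degrees are within a uniform distance of $\mu(Z^y)$. Local systems do not contribute to the stalk $B_y$, and $B_y=0$ unless $\rho$ meets $Z^y$. So $B$ is bounded below. Since $\Gamma_c$ has finite cohomological dimension, so is $E_\rho=LB$.

\emph{The Maslov class.} Suppose that $\mu(\gamma)>0$. Choose a path $\rho:\RR\to\tM$ with $\rho(s+1)=\gamma\rho(s)$. For its positive tail, $E_\rho$ is bounded below. By equivariance, its stalk is isomorphic to its own shift by $\mu(\gamma)$. So $E_\rho=0$. This contradicts Lemma \ref{lem:rays}, applied to the two tails. Hence $\mu=0$, and all the local systems $E_\rho$ and $E'_{\rho'}$ are bounded below.

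\emph{The ends.} The stalks of $E_\rho$ and $E'_\rho$ depend only on the end $e$ of $\tM$ to which $\rho$ converges. Let $\alpha(e)$ and $\beta(e)$ be their lowest degrees. Since $\tN$ is simply connected, the lowest homology on the left of Lemma \ref{lem:rays} is the tensor product of the lowest homologies of the two stalks. So both of these have rank one, and
\[
\alpha(e)+\beta(e')=2n-2
\]
whenever $e$ and $e'$ are represented by rays which are far apart. If $\tM$ has one end, this holds with $e=e'$, by the line above. In general it holds whenever $e\neq e'$.

Since $\Gamma$ is not virtually cyclic, $\tM$ has either one end or infinitely many. In both cases it follows that $\alpha$ and $\beta$ are constant, with $\alpha+\beta=2n-2$.

\emph{The representative.} Call $(x,y)$ \emph{far} if $x$ lies in an unbounded component of $\tM\setminus Z^y$. The points which are not far lie in a $\Gamma$-cocompact set. At a far point, $K^+$ has lowest degree $\alpha$ and $J^+$ has lowest degree $\beta$.

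The sheaf $(J^+)^*$ is right orthogonal to local systems, and it differs from $K=J^*$ by a local system. So $K^-=(J^+)^*$. At a far point, $K^-$ therefore lies in degrees $\leq n-\beta=\alpha+2-n$. Consider the fiber sequence
\[
K^-\longrightarrow T(K)\longrightarrow K^+[1].
\]
It shows that $\tau_{\geq\alpha+1}T(K)\to K^+[1]$ is an isomorphism at far points. Thus $K_0=K^{(\alpha+1)}$ vanishes at far points. This gives (1), by (S4). It also gives (2), because $LK_0\cong K^+[1]$ at far points.

Finally, the cones of the evaluation maps for $K_0$ are local systems, by Lemma \ref{lem:kernel}(3). By (1), they are supported within a bounded distance of the diagonal. Since $\tM$ and $\tN$ are noncompact, they vanish. This proves (3).
\end{proof}

\subsection{Proof of the main theorem}\label{ssec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The construction \eqref{eq:rep} is canonical, and $\mu=0$. So the sheaf $K_0$ of Proposition \ref{prop:normal} inherits the twisted equivariant structure of $K$, and descends to a twisted sheaf on $X$. By property (2), there is a twisted local system of rank one on $X$. This trivializes the twisting. We may therefore regard $K_0$ as an ordinary $\Gamma$-equivariant sheaf.

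By property (3), convolution with $K_0$ is a $\Gamma$-equivariant equivalence $\Sh(\tM)\simeq\Sh(\tN)$. On equivariant objects it induces an equivalence $\Sh(M)\simeq\Sh(N)$. The kernel of this equivalence is the direct image of $K_0$ under the covering $X\to M\times N$. By property (1), this kernel is constructible and simple along $\Lambda_\chi$. The equality of microsupports follows from Lemma \ref{lem:kernel}(1), applied to $K_0$ and to $K_0^*$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Part (1) is immediate. Part (2) follows by passing to compact objects and applying the comparison theorems of \cite{Kuo} and \cite{GPS}.

For (3), conjugation by the invertible kernel is an equivalence $\Sh(M\times M)\simeq\Sh(N\times N)$ which takes $k_{\Delta_M}$ to $k_{\Delta_N}$. The endomorphism algebras of these two objects are $C^*(M;k)$ and $C^*(N;k)$. Over $\mathbb{Q}$, commutative dg algebras which are quasi-isomorphic as associative algebras are quasi-isomorphic as commutative algebras \cite{CPRW}. So the Sullivan models of $M$ and $N$ agree.
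\end{proof}

\subsection{Two ends}\label{ssec:example}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Let $m=n-1$ and $M=S^1\times S^m$, with the round metric on $S^m$. Write $\sigma$ and $p$ for the covector components along the two factors. Choose a smooth function $\eta$ which equals $0$ on $(-\infty,-1]$ and $1$ on $[1,\infty)$. On $\{p\neq0\}$, take the time one map of the homogeneous Hamiltonian
\[
2\pi|p|\,\eta(\sigma/|p|).
\]
It is the identity where $|\sigma|\geq|p|$. So it extends by the identity to a contactomorphism $\chi$ of $S^*M$.

Suppose that $K$ satisfies the conclusion of Theorem \ref{thm:main}. Over each of the two caps $\{\pm\sigma>|p|\}$, it is locally isomorphic as a microsheaf to $k_\Delta[d_\pm]$, for some integer $d_\pm$.

To compare these integers, cut off the Hamiltonian near $p=0$ by a function of the conserved ratio $\sigma/|p|$, and quantize the resulting isotopy. Over a connected band which meets both caps, this kernel agrees with $K$ up to one global shift and a rank one local system. On the negative side of the band it is $k_\Delta$. On the positive side it is $k_{\Delta_{S^1}}\boxtimes W_{2\pi}$. Microlocally $W_{2\pi}\cong k_\Delta[d]$, and $d\geq m-1$ by Lemma \ref{lem:model}. So $d_+\neq d_-$.

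Let $\Sigma=\{0\}\times S^m$, and let $\Lambda'$ be its conormal at infinity, which $\chi$ fixes pointwise. Then $K$ induces an autoequivalence of $\Sh_{\Lambda'}(M)$. An object $F$ of this category has finite-dimensional stalks exactly when $\Hom(C,F)$ is finite-dimensional for every compact $C$. Hence $F=K\circ k_\Sigma$ has finite-dimensional stalks.

Let $V_0$ be the stalk of $F$ on $\Sigma$, and $V$ its stalk on the connected complement. The two generization maps $V_0\to V$ have fibers $k[d_+]$ and $k[d_-]$. If a map $V_0\to V$ has fiber $k[d]$, then the difference of the Poincar\'e polynomials of $V_0$ and $V$ is $t^d$ or $-t^{d+1}$. This forces $d_+=d_-$, a contradiction.
\end{proof}

\end{document}
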